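\documentclass[12pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,dsfont,enumitem}
\usepackage[round]{natbib}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\eop}{\hfill$\square$}

\title{\bf Strongly mixing time series that are not filters of white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ornstein asked in the 1970s whether every strongly mixing stationary process is Bernoulli, and hence a possibly nonlinear filter of independent noise. We show that the answer is negative and determine exactly which mixing rates make it positive. For every subexponential rate, we construct a finite-valued stationary process whose maximal correlation coefficients are bounded by that rate and which is not a filter of any independent sequence. Conversely, exponential decay of the strong mixing coefficients, even along a subsequence, implies the Bernoulli property on any standard state space. The construction stacks infinitely many hidden random walks on expander graphs. Their trajectories are separated by thresholding the measure of quantile excursion sets, a device resembling one used in white noise testing for functional time series.
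\end{abstract}

\section{Introduction}\label{sec:intro}

The asymptotic theory of time series has two standard ways of expressing weak dependence. The first requires events in the distant future to be nearly independent of events in the past, as in the strong mixing condition of \citet{rosenblatt}. The second requires the series to be a filter of white noise,
\begin{equation}\label{eq:filter}
X_t=F(\ldots,\xi_{t-1},\xi_t,\xi_{t+1},\ldots),
\end{equation}
where the $\xi_t$ are independent and identically distributed (i.i.d.), and then limits the influence of remote innovations. Physical dependence measures \citep{wu} and the $L^p$-$m$-approximability of functional time series \citep{hk} both start from a causal representation of this form.

A filter of white noise need not be strongly mixing, even if it is a first-order autoregression \citep{andrews}. The opposite implication is much less clear. In ergodic theory, the filters \eqref{eq:filter} are known as Bernoulli processes, and the following question goes back to Ornstein in the 1970s; see \citet{bradley05,bradley07}:
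\begin{center}
\emph{Is every strictly stationary, strongly mixing process Bernoulli?}
\end{center}
The answer is positive under the stronger condition of absolute regularity \citep{fo}. To our knowledge, the question has remained open for strong mixing, and also for $\rho$-mixing.

A counterexample has to meet two competing demands. To defeat every filter, it should carry information at arbitrarily large scales that survives corruption of a fixed fraction of the observations. To be strongly mixing, it must keep the past and the future from reading any common piece of this information. For the first demand, we use a criterion that resembles the basic reduction of \citet{los}. They summarize a curve by a single bit, which records whether its excursion set below a quantile curve has measure at most a given threshold. This bit depends only on how often the curve is low, and not on where or by how much. We write our criterion as such a bit for the gap between the outputs of two hidden trajectories, and design the outputs so that the bit equals one for all typical pairs at once. Summable thresholds then allow us to climb an infinite hierarchy of hidden states with a small total loss. The second demand is met by letting the hidden states move on expander graphs.

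Our contributions are the following:
\begin{itemize}[leftmargin=*]
\item We answer Ornstein's question in the negative. The counterexample takes finitely many values and is $\rho$-mixing at any prescribed subexponential rate.
\item We show that the failure can be almost total. The process can be chosen so that no filter of white noise reproduces more than an arbitrarily small fraction of its values.
\item We prove that exponential strong mixing implies the Bernoulli property. This gives a necessary and sufficient condition on the mixing rate.
\item We deduce that strongly mixing functional time series need not admit the representation on which $L^p$-$m$-approximability rests.
\end{itemize}

Section~\ref{sec:related} discusses earlier work. Section~\ref{sec:background} gives the definitions and a lemma on excursion sets. The main results are stated in Section~\ref{sec:main}, and the counterexample is built in Section~\ref{sec:construction}. Section~\ref{sec:application} treats functional time series, and Section~\ref{sec:discussion} concludes. All proofs are in the Supplement that follows.

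\section{Related works}\label{sec:related}

Results relating mixing to the Bernoulli property fall into two groups. The first consists of sufficient conditions. \citet{fo} proved that absolutely regular (weak Bernoulli) processes are Bernoulli, and the very weak Bernoulli condition characterizes the property for finite alphabets \citep{ornstein74,shields}. \citet{rudolph} showed that weakly mixing isometric extensions of Bernoulli shifts are Bernoulli, which rules out the most obvious counterexamples based on random walks on compact groups. \citet{dkr} proved that exponential decay of correlations implies the Bernoulli property for smooth maps preserving a smooth measure. That theorem is the closest analogue of our positive result, but it relies on the geometry of the map and does not apply to general processes. Our proof rests instead on the decomposition theorem that \citet{austin} developed for the weak Pinsker property.

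The second group consists of counterexamples under weaker assumptions. Strong mixing implies that the tail $\sigma$-field is trivial. \citet{ornstein73} constructed a non-Bernoulli process with trivial tail, and \citet{kalikow} showed that random walk in random scenery is another. \citet{ddkn} gave smooth non-Bernoulli systems that satisfy the central limit theorem. These works do not provide a strongly mixing process. Like Ornstein's example, ours is hierarchical and rests on keeping different blocks far apart in Hamming distance at every scale.

Several of our tools have other origins. Free subgroups of $SL_2(\ZZ)$ were used to produce graphs without short cycles by \citet{margulis}, and the expansion of these graphs is due to \citet{bg}. Feeding the output of one randomly chosen code into another is the concatenation principle of \citet{forney}. Perturbing a Gaussian noise and invoking hypercontractivity follows the cosiness argument of \citet{tsirelson} for filtrations, and is close in spirit to the blowing-up property studied by \citet{ms}. The excursion-set terminology comes from the functional quantile autocorrelation (FQA) framework of \citet{los}, who use the thresholded excursion measure to test for serial independence and do not consider representations by white noise.

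\section{Mixing, filters and excursion sets}\label{sec:background}

Let $X=\{X_t,\,t\in\ZZ\}$ be a strictly stationary process. Put $\mathcal F_-=\sigma(X_t,\,t\le0)$ and $\mathcal F_n=\sigma(X_t,\,t\ge n)$. For $n\ge1$, the strong mixing and maximal correlation coefficients are
\[
\alpha(n)=\sup_{A\in\mathcal F_-,\,B\in\mathcal F_n}|\PP(A\cap B)-\PP(A)\PP(B)|,\qquad
\rho(n)=\sup_{f\in L^2(\mathcal F_n)}\frac{\|\EE[f\mid\mathcal F_-]-\EE f\|_2}{\|f-\EE f\|_2},
\]
with $0/0=0$. They satisfy $\alpha(n)\le\rho(n)$. The process is \emph{strongly mixing} if $\alpha(n)\to0$, and \emph{$\rho$-mixing} if $\rho(n)\to0$.

By \emph{white noise} we mean an i.i.d.\ sequence $\xi=\{\xi_t,\,t\in\ZZ\}$ in a standard Borel space. We call $X$ a \emph{filter of white noise} if it has the law of a process \eqref{eq:filter} with $F$ measurable. We call $X$ \emph{Bernoulli} if its shift is measure-theoretically isomorphic to the shift of a white noise, possibly of infinite entropy. A Bernoulli process is a filter by definition, and the converse is a theorem of Ornstein \citep{ornstein74}. A \emph{stationary coupling} of two processes is a joint realization in which the sequence of pairs is strictly stationary.

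We now recall the reduction of \citet{los} in discrete form. Regard a window $\{1,\ldots,m\}$ as a grid on the unit interval, with measure $\mathcal L(A)=\#A/m$. Let $D$ be a random curve on a subset $I$ of the window. Its quantile curve and excursion set at level $\tau$ are
\[
q_\tau(t)=\inf\{x:\PP(D(t)\le x)\ge\tau\},\qquad \mathcal A_\tau=\{t\in I: D(t)\le q_\tau(t)\}.
\]
For a threshold $\beta>0$, set $\mathds 1_\beta(D,q_\tau)=1$ if $\mathcal L(\mathcal A_\tau)\le\beta$, and $\mathds 1_\beta(D,q_\tau)=0$ otherwise. We apply this indicator to the gap between the labels read along two paths.

\begin{lemma}\label{lem:exc}
Let $G$ be a finite set, let $Q\ge2$, and let $\varphi$ be a uniformly random map from $G$ to $\{1,\ldots,Q\}$. Let $s_t,s_t'\in G$, $t\in I$, be such that the $s_t$ are distinct and $s_t\ne s_t'$ for all $t$. Put $D(t)=|\varphi(s_t)-\varphi(s'_t)|$. Then $q_{1/Q}\equiv0$ and
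\[
\PP\big(\mathds 1_\beta(D,q_{1/Q})=0\big)\le 2^{\#I}\,Q^{-\beta m/2}.
\]
\end{lemma}

The bound does not involve the size of $G$. This allows us to fix the number of labels before choosing the hidden state space.

\section{The Bernoulli property under strong mixing}\label{sec:main}

\subsection{Subexponential rates}

Let $(a_n)_{n\ge1}$ be a sequence of positive numbers, and consider the following assumption:
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item\label{A1} $\liminf_{n\to\infty}n^{-1}\log a_n\ge0$.
\end{enumerate}
It holds for all polynomial and stretched exponential rates, and also for $a_n=\exp\{-n/\log(n+1)\}$.

\begin{theorem}\label{th:neg}
Suppose that Assumption~\ref{A1} holds, and let $\eta\in(0,1)$. There is a strictly stationary process $X$ with finitely many values such that:
\begin{enumerate}[label=(\roman*)]
\item $\alpha(n)\le\rho(n)\le a_n$ for every $n\ge1$;
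\item $\PP(X_0=F(\xi))\le\eta$ for every stationary coupling of $X$ with a white noise $\xi$ and every measurable $F$.
\end{enumerate}
In particular, $X$ is not a filter of white noise and is not Bernoulli.
\end{theorem}

Any choice with $a_n\to0$ answers Ornstein's question. Since (i) includes $n=1$, the correlation between the whole past and the whole future can be made as small as we wish. The alphabet depends on $(a_n)$ and $\eta$.

\subsection{Exponential rates}

For the converse, consider the following assumption on a process:
\begin{enumerate}[label=\textbf{(A\arabic*)},start=2]
\item\label{A2} There is $\vartheta>0$ such that $\alpha(n)\le e^{-\vartheta n}$ for infinitely many $n$.
\end{enumerate}

\begin{theorem}\label{th:pos}
Let $X$ be a strictly stationary process with values in a standard Borel space. If Assumption~\ref{A2} holds, then $X$ is Bernoulli.
\end{theorem}

No relation between $\vartheta$ and the size of the state space is required. The two theorems together identify the rates that force a representation by white noise.

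\begin{corollary}\label{cor:dich}
Let $(a_n)$ be a positive sequence. All strictly stationary processes in standard Borel spaces with $\alpha(n)\le a_n$ for every $n$ are Bernoulli if and only if
\[
\liminf_{n\to\infty}n^{-1}\log a_n<0.
\]
The same holds with $\rho$ in place of $\alpha$, and for the class of finite-valued processes.
\end{corollary}

\section{Construction of the counterexample}\label{sec:construction}

The process has hidden levels $r=1,2,\ldots$ Level $r$ is a random walk on a large finite group. At random times it emits a short label of its position, and this label alters the step taken by level $r-1$. Only the labels of level $1$ are observed. Throughout this section, $(a_n)$ and $\eta$ are as in Theorem~\ref{th:neg}.

\subsection{Free generators and expansion}

The matrices
\[
M_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad M_2=\begin{pmatrix}1&0\\2&1\end{pmatrix}
\]
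generate a free group. Hence the conjugates $M_2^{-j}M_1M_2^{j}$, $j\ge0$, form a free basis of a subgroup of $SL_2(\ZZ)$. Rename them $g_1,g_2,c_0,c_1,c_2,\ldots$ Let $\mathcal S=\{\id,g_1^{\pm1},g_2^{\pm1}\}$, let $\nu$ be the uniform law on $\mathcal S$, and let $\mathcal S^k$ be the set of products of $k$ elements of $\mathcal S$.

By \citet[Theorem~1]{bg}, the Cayley graphs of $SL_2(\ZZ/N\ZZ)$ with respect to a fixed finite set generating a non-elementary subgroup of $SL_2(\ZZ)$ are expanders as the prime $N$ tends to infinity. This applies to $\{g_1,g_2\}$. Since $\id\in\mathcal S$, there are $\lambda\in(0,1)$ and $N_*$ such that, for every prime $N\ge N_*$,
\begin{equation}\label{eq:gap}
\Big\|\sum_{g\in\mathcal S}\nu(g)\psi(\,\cdot\,g)\Big\|_2\le\lambda\|\psi\|_2
\quad\text{for all mean-zero functions $\psi$ on }SL_2(\ZZ/N\ZZ).
\end{equation}

Consider a product
\begin{equation}\label{eq:word}
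c_{y_1}w_1\,c_{y_2}w_2\cdots c_{y_j}w_j,\qquad j\ge0,\quad w_i\in\langle g_1,g_2\rangle .
\end{equation}
Once each $w_i$ is written in reduced form, the whole word is reduced, because the $c_y$ occur only with positive exponents. Thus the product determines $j$ and all the pairs $(y_i,w_i)$.

\subsection{Choice of the parameters}

For $q\in(0,1]$ and $K\ge1$, put $\hh(q,K)=q+2q\log(K/q)$. This function will bound the growth rate of the number of sparse sequences. The parameters are chosen in three steps, each completed for all $r$ before the next begins.

\medskip\noindent\emph{Step 1: rates and alphabets.} Set $\beta_r=2^{-r}\eta^2/9$. We choose $\varepsilon_r>0$ and $h_r,p_r\in(0,1]$, and define
\[
\gamma_r=1-h_r(1-\lambda),\qquad k_r=\Big\lfloor\frac{\varepsilon_r}{8p_r}\Big\rfloor,\qquad
Q_r=\Big\lceil\exp\frac{20\varepsilon_r}{\beta_rp_r}\Big\rceil .
\]
We require that
\begin{equation}\label{eq:par}
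\hh(h_r,5)\le\varepsilon_r,\qquad \hh(p_r,1)\le\varepsilon_r/2,\qquad
\lambda^{k_r}\gamma_r^{\,n}\le a_n\quad\text{for all }n\ge1.
\end{equation}
For $r=1$, take $h_1=p_1=1$ and $\varepsilon_1$ large enough. For $r\ge2$, take $\varepsilon_r=\beta_r\varepsilon_{r-1}/42$, then $h_r$ small enough, and then $p_r\le2^{-r}$ small enough. The last condition in \eqref{eq:par} can be met because Assumption~\ref{A1} gives $\inf_na_n\gamma_r^{-n}>0$.

\medskip\noindent\emph{Step 2: time scales.} Let $L_r=\lceil4/(\beta_rp_r)\rceil$. Choose an integer $T_r$ such that
\begin{equation}\label{eq:T}
T_r\ge\max\Big\{\frac{L_r}{\beta_r},\frac{L_{r+1}}{\beta_{r+1}}\Big\},\qquad
\frac{\gamma_r^{T_r}}{1-\gamma_r}\le\frac{\beta_rp_r}2 .
\end{equation}

\noindent\emph{Step 3: state spaces.} Choose a prime $N_r\ge\max\{N_*,r\}$, and put $G_r=SL_2(\ZZ/N_r\ZZ)$ and $m_r=\lceil\varepsilon_r^{-1}\log\#G_r\rceil$. We take $N_r$ so large that:
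\begin{enumerate}[label=\textbf{(C\arabic*)}]
\item\label{C1} The finitely many products \eqref{eq:word} with $0\le j\le T_r$, $0\le y_i\le Q_{r+1}$ and $w_i\in\mathcal S^{k_r+1}$ remain distinct in $G_r$.
\item\label{C2} $m_r/\#G_r\le\beta_rp_r/2$.
\item\label{C3} For each $q\in\{h_r,p_r,p_{r+1}\}$, a binomial variable with parameters $(m_r,q)$ exceeds $2qm_r$ with probability at most $\beta_rp_r/6$.
\end{enumerate}
Each condition holds for all sufficiently large primes. Matrices acting on $G_r$ are always reduced modulo $N_r$.

\subsection{Choice of the labels}

A \emph{trajectory} of level $r$ consists of a point $s_0\in G_r$ and, for $t=1,\ldots,m_r$, of
\[
y_t\in\{0,\ldots,Q_{r+1}\},\qquad u_t\in\mathcal S,\qquad e_t\in\{0,1\},\qquad v_t\in\mathcal S^{k_r},
\]
with $v_t=\id$ whenever $e_t=0$. Its states are $s_t=s_{t-1}c_{y_t}u_tv_t$. We call it \emph{typical} if
\[
\#\{t:y_t\ne0\}\le2p_{r+1}m_r,\qquad \#\{t:u_t\ne\id\}\le2h_rm_r,\qquad \#\{t:e_t=1\}\le2p_rm_r .
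\]
For an ordered pair of trajectories, with primes marking the second, let
\[
I=\big\{1\le t\le m_r:\ e_t=1,\ s_t\ne s'_t,\ s_t\notin\{s_1,\ldots,s_{t-1}\}\big\}.
\]
Lemma~\ref{lem:exc} is strong enough to make the excursion indicator equal to one for all typical pairs simultaneously.

\begin{lemma}\label{lem:labels}
For each $r$, there is a map $\varphi_r:G_r\to\{1,\ldots,Q_r\}$ such that every pair of typical trajectories of level $r$ satisfies
\[
\mathcal L\big(\{t\in I:\varphi_r(s_t)=\varphi_r(s'_t)\}\big)\le\beta_rp_r .
\]
\end{lemma}

We fix such maps from now on. They are deterministic.

\subsection{The process and its properties}

Take innovations $\zeta_t^r=(U_t^r,E_t^r,V_t^r)$ that are independent over $r$ and $t$, with the following law. The variable $U_t^r$ has law $(1-h_r)\delta_{\id}+h_r\nu$ and is independent of $(E_t^r,V_t^r)$. The variable $E_t^r$ equals one with probability $p_r$ and zero otherwise. Given $E_t^r=1$, the variable $V_t^r$ has the convolution law $\nu^{*k_r}$; given $E_t^r=0$, it equals $\id$. The states $S_t^r\in G_r$ and the outputs $Y_t^r$ obey
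\begin{equation}\label{eq:dyn}
S_t^r=S_{t-1}^r\,c_{Y_t^{r+1}}\,U_t^rV_t^r,\qquad Y_t^r=E_t^r\,\varphi_r(S_t^r).
\end{equation}
We say that level $r$ \emph{emits} at time $t$ if $E_t^r=1$. Write $S_t=(S_t^r)_{r\ge1}$ and $\zeta_t=(\zeta_t^r)_{r\ge1}$.

\begin{lemma}\label{lem:exist}
There is a strictly stationary process $\Xi=\{(S_t,\zeta_t),\,t\in\ZZ\}$ satisfying \eqref{eq:dyn} such that the $S_0^r$, $r\ge1$, are independent and uniform, and $(\zeta_t)_{t\ge1}$ is independent of $(S_t,\zeta_t)_{t\le0}$.
\end{lemma}

The observed process is
\[
X_t=Y_t^1=\varphi_1(S_t^1)\in\{1,\ldots,Q_1\}.
\]
Each level takes $k_r$ expander steps immediately before it emits. The future therefore never sees a state that is known to the past, however long a level remains silent. This is the source of the mixing.

\begin{proposition}\label{prop:mix}
The process $X$ satisfies $\rho(n)\le\sup_r\lambda^{k_r}\gamma_r^{\,n}$ for all $n\ge1$.
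\end{proposition}

Now consider a stationary coupling of two copies $\Xi$ and $\Xi'$. We call $t$ a \emph{false coincidence} at level $r$ if $Y_t^r=Y_t'^{\,r}\ne0$ but $S_t^r\ne S_t'^{\,r}$. The bound on excursion measures in Lemma~\ref{lem:labels} makes these times rare, whatever the coupling.

\begin{proposition}\label{prop:false}
In every stationary coupling of two copies of $\Xi$, a given time is a false coincidence at level $r$ with probability at most $3\beta_rp_r$.
\end{proposition}

By \ref{C1}, a single differing input keeps the two states of level $r$ apart for a time of order at least $T_r$. This is much longer than the spacing of the emissions of level $r+1$. Together with Proposition~\ref{prop:false}, it carries agreement up the hierarchy with a summable loss.

\begin{proposition}\label{prop:rigid}
In every stationary coupling of two copies of $\Xi$, and for every $r\ge1$,
\[
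\PP(S_0^r=S_0'^{\,r})\ge\PP(X_0=X_0')-\eta^2 .
\]
\end{proposition}

Filters of white noise cannot behave in this way. A slight perturbation of a Gaussian noise changes few values of the filter, yet it changes any uniform variable on a large enough set with probability close to one. This contrast proves Theorem~\ref{th:neg}(ii).

\section{Application to functional time series}\label{sec:application}

A strictly stationary functional time series $\{\mathcal X_t,\,t\in\ZZ\}$ in $L^2([0,1])$ can be $L^p$-$m$-approximable only if it is a causal filter of white noise \citep{hk}. Our results describe how this requirement relates to strong mixing. They also show that it cannot be inferred from the decay of the FQA, which is the lagged correlation of the excursion indicators of the curves.

\begin{corollary}\label{cor:fts}
\begin{enumerate}[label=(\roman*)]
\item Under Assumption~\ref{A1}, there is a strictly stationary functional time series with smooth, uniformly bounded curves and $\rho(n)\le a_n$ for all $n$ that is not a filter of white noise. It is not $L^p$-$m$-approximable for any $p$. Whenever defined, its FQA at lag $l\ge1$ is at most $a_l$ in absolute value, at all quantile levels and thresholds.
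\item Every strictly stationary functional time series satisfying Assumption~\ref{A2} is a filter of white noise.
\end{enumerate}
\end{corollary}

Thus limit theorems proved for filters do not cover the strongly mixing case at any subexponential rate, even for bounded data. In (ii), the filter is two-sided, and we make no claim about the decay of its dependence on remote innovations.

\section{Conclusions and discussion}\label{sec:discussion}

Strong mixing does not imply the Bernoulli property, and neither does $\rho$-mixing. A bound on the mixing coefficients forces this property exactly when it is exponentially small along a subsequence. The two proofs meet at the same point. In the counterexample, level $r$ can transmit only a small amount of information per unit time, so it must receive little noise and forget slowly. Under an exponential rate, any such low-entropy information is forgotten across a gap that is negligible in Hamming distance.

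Some questions remain. We do not know whether exponential strong mixing always yields a causal representation. It would also be interesting to know whether a counterexample exists under the interlaced $\rho^*$-mixing condition, which allows the two sets of times to alternate.

\appendix
\section*{Supplement}
\renewcommand{\thesection}{S\arabic{section}}
\setcounter{section}{0}
\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:exc}}

For each $t\in I$, the labels $\varphi(s_t)$ and $\varphi(s_t')$ are independent and uniform. Hence $\PP(D(t)=0)=1/Q$ and $q_{1/Q}(t)=0$. If the indicator vanishes, then $D=0$ on some $J\subset I$ with $\#J>\beta m$.

Fix such a set $J$, and consider the graph formed by the edges $\{s_t,s'_t\}$, $t\in J$, and their endpoints. It has $v\ge\#J$ vertices, because the $s_t$ are distinct. Each component has at least two vertices, so there are $k\le v/2$ components. We have $D=0$ on $J$ exactly when $\varphi$ is constant on each component. This has probability $Q^{-(v-k)}\le Q^{-\beta m/2}$. Summing over $J$ gives the result. \eop

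\subsection{Proof of Lemma~\ref{lem:labels}}

We have $\hh(q,K)=\hh(q,1)+2q\log K$ and $\hh(q,1)\ge q$. So \eqref{eq:par} gives $2p_r\le\varepsilon_r$ and
\[
\hh(p_r,5^{k_r})\le\frac{\varepsilon_r}2+\frac{\varepsilon_r\log5}{4}\le\varepsilon_r .
\]
Since $\log Q_r\le20\varepsilon_r/(\beta_rp_r)+1$, we also have
\[
\hh(p_r,Q_r)\le\frac{\varepsilon_r}2+\frac{40\varepsilon_r}{\beta_r}+2p_r\le\frac{42\varepsilon_r}{\beta_r}.
\]
Used at level $r+1$, this gives $\hh(p_{r+1},Q_{r+1})\le\varepsilon_r$.

Write $m=m_r$. The number of ways to select at most $2qm$ of $m$ positions, and to give each one of $K$ marks, is
\[
\sum_{i\le2qm}\binom miK^i\le\Big(\frac Kq\Big)^{2qm}\sum_{i=0}^m\binom miq^i\le e^{m\hh(q,K)}.
\]
Apply this to $(y_t)$, to $(u_t)$ and to $(e_t,v_t)$, and use $\#G_r\le e^{\varepsilon_rm}$. It follows that there are at most $e^{4\varepsilon_rm}$ typical trajectories.

Choose $\varphi_r$ uniformly at random. For a fixed typical pair, the set $I$ satisfies the hypotheses of Lemma~\ref{lem:exc}, and $\#I\le2p_rm\le\varepsilon_rm$. By that lemma with threshold $\beta_rp_r$, the required inequality fails for this pair with probability at most
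\[
e^{\varepsilon_rm}\,Q_r^{-\beta_rp_rm/2}\le e^{-9\varepsilon_rm}.
\]
There are at most $e^{8\varepsilon_rm}$ typical pairs, so some $\varphi_r$ works for all of them. \eop

\subsection{Proof of Lemma~\ref{lem:exist}}

Since $\sum_rp_r<\infty$, almost surely only finitely many levels emit at each time. Fix $\zeta_t$, and let $R$ be such that no level above $R$ emits. For $r\ge R$, we have $Y_t^{r+1}=0$, so \eqref{eq:dyn} determines $S_t^r$ from $S_{t-1}^r$. The remaining states are then determined for $r=R-1,\ldots,1$ in turn. Thus $S_t$ is a measurable function of $(S_{t-1},\zeta_t)$. Moreover, $S_t^r$ is $S_{t-1}^r$ multiplied by an element depending only on $(S_{t-1}^j)_{j>r}$ and $(\zeta_t^j)_{j\ge r}$.

Suppose that $S_{t-1}$ has independent uniform coordinates and is independent of $\zeta_t$. Given $\zeta_t$ and $(S_{t-1}^j)_{j>r}$, the states $(S_t^j)_{j>r}$ are known and $S_t^r$ is uniform. This holds for every $r$, so $S_t$ again has independent uniform coordinates. Starting from this law at time zero gives a stationary sequence $(S_t,\zeta_t)_{t\ge1}$. Its two-sided stationary extension has the stated properties. \eop

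\medskip
We record a consequence of this argument for later use. For $t\ge1$, the variables $S_t^r$ and $Y_t^r$ are functions of $(S_0^j)_{j\ge r}$ and of the innovations of levels $j\ge r$ at times $1,\ldots,t$.

\subsection{Proof of Proposition~\ref{prop:mix}}

Fix $n\ge1$. Let $\tau_r$ be the first time $t\ge n$ at which level $r$ emits, and put $Z^r=S^r_{\tau_r}$. Let $\mathcal R$ be the $\sigma$-field generated by all the $E_t^r$ with $t\ge1$, and by the innovations of each level $r$ at the times after $\tau_r$. We write $Z^{>r}=(Z^j)_{j>r}$, and similarly $Z^{\ge r}$, $S_0^{>r}$ and $S_0^{\ge r}$.

\medskip\noindent\emph{Step 1: the future is a function of $\mathcal R$ and $(Z^r)_{r\ge1}$.} Fix $n'\ge n$. Almost surely, all sufficiently high levels are silent on $[n,n']$, and $\mathcal R$ determines which ones. The outputs of level $r$ vanish on $[n,\tau_r)$. By \eqref{eq:dyn}, its outputs on $[\tau_r,n']$ are determined by $Z^r$, by $\mathcal R$, and by the outputs of level $r+1$ on $[n,n']$. Descending induction on $r$ proves the claim for $X_n,\ldots,X_{n'}$.

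\medskip\noindent\emph{Step 2: contraction at one level.} Let $\mathcal H_r$ be generated by $\mathcal R$, by $S_0^{>r}$, and by the innovations of the levels above $r$ at positive times. Then $\tau_r$, $Z^{>r}$ and $(Y_t^{r+1})_{t\ge1}$ are $\mathcal H_r$-measurable, and
\[
Z^r=S_0^r\prod_{t=1}^{\tau_r}c_{Y_t^{r+1}}U_t^rV_t^r .
\]
Given $\mathcal H_r$, the variables $S_0^r$, $U_t^r$ and $V_t^r$, $1\le t\le\tau_r$, are independent. Under this conditioning, $S_0^r$ is uniform, each $U_t^r$ has its original law, and $V^r_{\tau_r}$ has law $\nu^{*k_r}$. In particular, $Z^r$ is uniform and independent of $\mathcal H_r$. Hence the $Z^r$ are independent of each other and of $\mathcal R$.

Averaging a mean-zero function on $G_r$ over a random right translation preserves its mean and does not increase its $L^2$ norm. By \eqref{eq:gap}, averaging over $U_t^r$ multiplies the norm by at most $\gamma_r$, and averaging over $V_{\tau_r}^r$ multiplies it by at most $\lambda^{k_r}$. Since $\tau_r\ge n$, every $\mathcal H_r$-measurable mean-zero function $\psi$ on $G_r$ satisfies
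\begin{equation}\label{eq:contract}
\big\|\EE[\psi(Z^r)\mid\mathcal H_r,S_0^r]\big\|_2\le\lambda^{k_r}\gamma_r^{\,n}\,\|\psi(Z^r)\|_2 .
\end{equation}

\noindent\emph{Step 3: summing over levels.} Let $f\in L^2(\mathcal F_n)$ have mean zero, and put
\[
f_r=\EE[f\mid\mathcal R,Z^{\ge r}]-\EE[f\mid\mathcal R,Z^{>r}].
\]
By Step~1 and the independence in Step~2, we have the orthogonal decomposition $f=\EE[f\mid\mathcal R]+\sum_{r\ge1}f_r$ in $L^2$. Each $f_r$ has the form $\psi(Z^r)$ with $\psi$ as in \eqref{eq:contract}.

Let $\mathcal P=\sigma(S_t,\zeta_t;\,t\le0)$, which contains $\mathcal F_-$. The term $\EE[f\mid\mathcal R]$ is centered and independent of $\mathcal P$. The term $f_r$ is a function of $S_0^{\ge r}$ and of innovations at positive times. Therefore
\[
\bar f_r:=\EE[f_r\mid\mathcal P]=\EE[f_r\mid S_0^{\ge r}],
\]
and \eqref{eq:contract} gives $\|\bar f_r\|_2\le\lambda^{k_r}\gamma_r^{\,n}\|f_r\|_2$. Since $\EE[f_r\mid\mathcal H_r]=0$, we also have $\EE[\bar f_r\mid S_0^{>r}]=0$. For $j>r$, the variable $\bar f_j$ is a function of $S_0^{>r}$, so it is orthogonal to $\bar f_r$. We conclude that
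\[
\|\EE[f\mid\mathcal F_-]\|_2^2\le\|\EE[f\mid\mathcal P]\|_2^2=\sum_r\|\bar f_r\|_2^2
\le\Big(\sup_r\lambda^{k_r}\gamma_r^{\,n}\Big)^2\|f\|_2^2 .
\]
This proves the proposition. \eop

\subsection{Proof of Proposition~\ref{prop:false}}

On the window $\{1,\ldots,m_r\}$, each copy produces the trajectory with initial point $S_0^r$ and entries $(Y_t^{r+1},U_t^r,E_t^r,V_t^r)$. We have $Y_t^{r+1}\ne0$ exactly when $E_t^{r+1}=1$, and $\PP(U_t^r\ne\id)\le h_r$. By \ref{C3}, each trajectory fails to be typical with probability at most $\beta_rp_r/2$.

Next we bound the probability that a state is revisited. For $1\le j\le T_r$, condition \ref{C1} gives $S_j^r\ne S_0^r$. For $j>T_r$, condition on the inputs $Y_1^{r+1},\ldots,Y_j^{r+1}$, which are independent of the innovations of level $r$ at positive times. The function $\mathds 1_{\{\id\}}-1/\#G_r$ has mean zero, and its $\ell^2$ norm under counting measure is at most one. Averaging it over the $j$ steps and evaluating at $\id$, we obtain from \eqref{eq:gap} that
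\[
\PP(S_j^r=S_0^r)\le\frac1{\#G_r}+\gamma_r^{\,j}.
\]
Call $t\le m_r$ a \emph{repeat} if $S_t^r\in\{S_1^r,\ldots,S_{t-1}^r\}$. By stationarity, \eqref{eq:T} and \ref{C2}, each $t$ is a repeat with probability at most
\[
\frac{m_r}{\#G_r}+\frac{\gamma_r^{T_r}}{1-\gamma_r}\le\beta_rp_r .
\]

A false coincidence in the window that is not a repeat lies in $I$ and satisfies $\varphi_r(S_t^r)=\varphi_r(S_t'^{\,r})$. If both trajectories are typical, Lemma~\ref{lem:labels} shows that there are at most $\beta_rp_rm_r$ such times. Otherwise there are at most $m_r$. The expected number of false coincidences in the window is therefore at most
\[
\beta_rp_rm_r+\beta_rp_rm_r+2\cdot\frac{\beta_rp_r}{2}\,m_r=3\beta_rp_rm_r .
\]
The coupling is stationary, so dividing by $m_r$ completes the proof. \eop

\subsection{Proof of Proposition~\ref{prop:rigid}}

Let $\mathcal B_r=\{t:S_t^r=S_t'^{\,r}\}$ and $\pi_r=\PP(0\in\mathcal B_r)$.

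\medskip\noindent\emph{Step 1: the gaps in $\mathcal B_r$ are long.} Suppose that $t<t'$ belong to $\mathcal B_r$ and $t'-t\le T_r$. The steps of the two copies over $(t,t']$ then have the same product in $G_r$. By \ref{C1} and the uniqueness in \eqref{eq:word}, the steps agree one by one. Hence
\begin{equation}\label{eq:fill}
\{t,\ldots,t'\}\subset\mathcal B_r,\qquad Y_u^{r+1}=Y_u'^{\,r+1}\quad\text{for }t<u\le t'.
\end{equation}
Call $t\in\mathcal B_r$ an \emph{entrance} if $t-1\notin\mathcal B_r$, and an \emph{exit} if $t+1\notin\mathcal B_r$. By \eqref{eq:fill}, distinct entrances are more than $T_r$ apart, and so are distinct exits. By stationarity, a given time is an entrance with probability at most $1/T_r$, and the same bound holds for exits.

\medskip\noindent\emph{Step 2: climbing one level.} Write $L=L_{r+1}$, $p=p_{r+1}$ and $\beta=\beta_{r+1}$. Consider the following four events:
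\begin{enumerate}[label=(\alph*)]
\item $\mathcal B_r$ has an exit in $\{0,\ldots,L-1\}$;
\item level $r+1$ of the first copy emits fewer than $Lp/2$ times in $\{1,\ldots,L\}$;
\item there are at least $Lp/2$ false coincidences at level $r+1$ in $\{1,\ldots,L\}$;
\item $\mathcal B_{r+1}$ has an entrance in $\{1,\ldots,L\}$.
\end{enumerate}
By Step~1 and \eqref{eq:T}, events (a) and (d) each have probability at most $\beta$. By Chebyshev's inequality, (b) has probability at most $4/(Lp)\le\beta$. By Proposition~\ref{prop:false} and Markov's inequality, (c) has probability at most $6\beta$.

Suppose that $0\in\mathcal B_r$ and that none of the four events occurs. Since (a) fails, $\{0,\ldots,L\}\subset\mathcal B_r$. By \eqref{eq:fill}, the outputs of level $r+1$ then agree on $\{1,\ldots,L\}$. Since (b) and (c) fail, some emission time in this window is not a false coincidence, and so it belongs to $\mathcal B_{r+1}$. Since (d) fails, it follows that $0\in\mathcal B_{r+1}$. We have proved that
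\[
\pi_{r+1}\ge\pi_r-9\beta_{r+1}.
\]

\noindent\emph{Step 3: the first level.} Level $1$ always emits. Proposition~\ref{prop:false} therefore gives $\pi_1\ge\PP(X_0=X_0')-3\beta_1$. The result follows by induction, because $9\sum_r\beta_r=\eta^2$. \eop

\subsection{Proof of Theorem~\ref{th:neg}}

Part (i) follows from Proposition~\ref{prop:mix} and \eqref{eq:par}.

For part (ii), we use a standard fact. If two processes are jointly stationary, the conditional law of one given the other commutes with the shift almost surely. Drawing a process from such a conditional law thus preserves joint stationarity.

Take a stationary coupling of $X$ with a white noise. Every white noise has the law of a coordinatewise function of i.i.d.\ standard normal variables. Draw these variables from their conditional law given the noise, and independently draw $\Xi$ from its conditional law given $X$. We may therefore assume that $\xi$ is an i.i.d.\ standard normal sequence and that $(\Xi,\xi)$ is stationary.

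Fix $\theta\in(0,1)$. Put $\xi'=\theta\xi+\sqrt{1-\theta^2}\,\xi''$, where $\xi''$ is an independent copy of $\xi$. Given $(\xi,\xi')$, draw $\Xi$ and $\Xi'$ independently from the conditional law of the system, evaluated at $\xi$ and at $\xi'$, respectively. This is a stationary coupling of two copies of $\Xi$.

The hypercontractive inequality of \citet{nelson} states that $\EE[f(\xi)f(\xi')]\le\|f(\xi)\|_{1+\theta}^2$. Apply it to $f_s(\xi)=\PP(S_0^r=s\mid\xi)$, which takes values in $[0,1]$ and has mean $1/\#G_r$. We obtain
\[
\PP(S_0^r=S_0'^{\,r})=\sum_{s\in G_r}\EE[f_s(\xi)f_s(\xi')]
\le\#G_r\cdot(\#G_r)^{-2/(1+\theta)}=(\#G_r)^{-\frac{1-\theta}{1+\theta}}.
\]
The right-hand side tends to zero as $r\to\infty$. Proposition~\ref{prop:rigid} then gives $\PP(X_0=X_0')\le\eta^2$.

Now put $b_x(\xi)=\PP(X_0=x\mid\xi)$ for $x=1,\ldots,Q_1$, and $b_x=0$ for all other $x$. We have shown that $\sum_x\EE[b_x(\xi)b_x(\xi')]\le\eta^2$ for every $\theta<1$. The Ornstein--Uhlenbeck semigroup is strongly continuous on $L^2$, so letting $\theta\uparrow1$ yields $\sum_x\EE[b_x(\xi)^2]\le\eta^2$. Finally,
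\[
\PP(X_0=F(\xi))=\EE\big[b_{F(\xi)}(\xi)\big]\le\Big(\sum_x\EE[b_x(\xi)^2]\Big)^{1/2}\le\eta .
\]
A representation \eqref{eq:filter} would give a stationary coupling in which this probability equals one. Hence $X$ is not a filter of white noise. \eop

\subsection{Proof of Theorem~\ref{th:pos}}

For laws on $\mathbb A^n$ with $\mathbb A$ finite, let $\bar d_n$ be the smallest expected fraction of differing coordinates over all couplings. Write $H$ for entropy, $\mathrm I$ for mutual information and $\mathrm{KL}$ for relative entropy. For a random vector $(B_1,\ldots,B_k)$ with law $\mu$, put $\mathrm{TC}(\mu)=\sum_iH(B_i)-H(B_1,\ldots,B_k)$. We use three published results.

\begin{enumerate}[label=(R\arabic*)]
\item A finite-valued stationary ergodic process is Bernoulli if it is very weak Bernoulli \citep{ornstein74,shields}. This means that, for each $\epsilon>0$, there is $n$ such that for all $m\ge0$,
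\[
\EE\,\bar d_n\big(\Law(X_1,\ldots,X_n\mid X_{-m},\ldots,X_0),\ \Law(X_1,\ldots,X_n)\big)<\epsilon .
\]
\item A system generated by an increasing sequence of Bernoulli factors is Bernoulli, with infinite entropy allowed \citep{ornstein74}.
\item For each $\epsilon>0$, there are $K,\kappa>0$ with the following property \citep[Theorems~B and~C]{austin}. For every finite alphabet $\mathbb A$ and all sufficiently large $k$, every law $\mu$ on $\mathbb A^k$ is a mixture $\sum_{j=1}^M\omega_j\mu_j$ such that $M\le Ke^{K\,\mathrm{TC}(\mu)}$, $\omega_1<\epsilon$, and
\[
\bar d_k(\mu',\mu_j)\le\frac{\mathrm{KL}(\mu'\,\|\,\mu_j)}{\kappa k}+\epsilon
\qquad\text{for all $j\ge2$ and all laws $\mu'$}.
\]
The constants $K$ and $\kappa$ do not depend on $\mathbb A$.
\end{enumerate}

Choose an increasing sequence of finite partitions that generates the Borel $\sigma$-field of the state space. Replacing each $X_t$ by its cell does not increase $\alpha(n)$. By (R2), we may therefore assume that $X$ takes values in a finite set $\mathbb A$. Since $\alpha(n)$ is nonincreasing, Assumption~\ref{A2} implies strong mixing and hence ergodicity.

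Let $\bar H$ be the entropy rate, and put $\delta_j=j^{-1}H(X_1,\ldots,X_j)-\bar H$. Then $\delta_j\ge0$ and $\delta_j\to0$. Fix $\epsilon>0$, take $K$ and $\kappa$ from (R3), and choose $\ell$ with $K\delta_\ell\le\vartheta\epsilon/2$. Let $g$ be a large integer with $\alpha(g)\le e^{-\vartheta g}$, and set
\[
k=\lfloor g/(\epsilon\ell)\rfloor,\qquad n=k\ell,\qquad B=(X_{g+1},\ldots,X_{g+n}),\qquad \Pi=(X_{-m},\ldots,X_0).
\]
None of the bounds below depends on $m$.

Regard the law $\mu$ of $B$ as a law on $(\mathbb A^\ell)^k$. Then $\mathrm{TC}(\mu)=n(\delta_\ell-\delta_n)\le g\delta_\ell/\epsilon$. So (R3) decomposes $\mu$ into $M\le Ke^{\vartheta g/2}$ components. Draw an index $J$ with
\[
\PP(J=j\mid B,\Pi)=\omega_j\mu_j(B)/\mu(B).
\]
Then $J$ has law $(\omega_j)$, and $B$ has law $\mu_j$ given $J=j$.

For any $A\in\mathcal F_g$, we have $\EE|\PP(A\mid\Pi)-\PP(A)|\le2\alpha(g)$. The same bound holds for $[0,1]$-valued functions of $B$, since these are averages of indicators. Consequently,
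\begin{equation}\label{eq:tv}
\frac12\sum_{j=1}^M\EE\,\big|\PP(J=j\mid\Pi)-\omega_j\big|\le M\alpha(g)\le Ke^{-\vartheta g/2}.
\end{equation}
Moreover, $J$ and $\Pi$ are independent given $B$, and $H(B\mid\Pi)\ge H(B\mid X_t,\,t\le g)=n\bar H$. Hence
\begin{equation}\label{eq:info}
\EE\,\mathrm{KL}\big(\Law(B\mid\Pi,J)\,\|\,\mu_J\big)=\mathrm I(B;\Pi\mid J)\le\mathrm I(B;\Pi)\le n\delta_n .
\end{equation}

We compare $\Law(B\mid\Pi)$ with $\mu$ through the intermediate law $\sum_j\PP(J=j\mid\Pi)\mu_j$. The distance $\bar d_k$ is jointly convex and is bounded by the total variation distance. It also dominates $\bar d_n$, because a block of $\ell$ letters differs whenever one of its letters does. The event $J=1$ contributes at most $\epsilon$. Thus (R3), \eqref{eq:tv} and \eqref{eq:info} give
\[
\EE\,\bar d_n\big(\Law(B\mid\Pi),\mu\big)\le2\epsilon+\frac{\ell\,\delta_n}{\kappa}+Ke^{-\vartheta g/2}.
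\]
Here $\ell$ is fixed, and $n\to\infty$ as $g\to\infty$. For a large admissible $g$, the right-hand side is at most $3\epsilon$, and $g/(g+n)\le2\epsilon$. Extending the couplings arbitrarily to the first $g$ coordinates gives
\[
\EE\,\bar d_{g+n}\big(\Law(X_1,\ldots,X_{g+n}\mid\Pi),\ \Law(X_1,\ldots,X_{g+n})\big)\le5\epsilon
\]
for every $m$. Since $\epsilon$ is arbitrary, $X$ is very weak Bernoulli, and (R1) completes the proof. \eop

\subsection{Proofs of Corollaries~\ref{cor:dich} and~\ref{cor:fts}}

If $\liminf n^{-1}\log a_n<0$, then either $\alpha(n)\le a_n$ or $\rho(n)\le a_n$ implies Assumption~\ref{A2}, and Theorem~\ref{th:pos} applies. Otherwise, Assumption~\ref{A1} holds, and Theorem~\ref{th:neg} gives a finite-valued counterexample for both coefficients. This proves Corollary~\ref{cor:dich}.

For Corollary~\ref{cor:fts}(i), assign distinct smooth curves to the finitely many values of the process in Theorem~\ref{th:neg}. The resulting series has the same mixing coefficients. A representation of it as a filter would give one for $X$. Its FQA at lag $l$ is a correlation between a function of $X_0$ and a function of $X_l$, so its absolute value is at most $\rho(l)$. Part (ii) is Theorem~\ref{th:pos} for the separable Hilbert space $L^2([0,1])$. \eop

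\end{document}
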